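\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}\newtheorem{rem}[equation]{Remark}
\theoremstyle{definition}\newtheorem{defi}[equation]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}_2}\newcommand{\PSL}{\mathrm{PSL}_2}\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\G}{\mathcal G}\newcommand{\V}{\mathcal V}\newcommand{\Av}{\mathcal P}
\newcommand{\area}{\operatorname{area}}\newcommand{\im}{\operatorname{Im}}
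\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Automorphisms of modular curves with few cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compact modular curves attached to arbitrary subgroups of finite index of $\PSL(\Z)$, congruence or not. We prove that if the genus $g$ is large and there are at most $g^{1/2-\eps}$ cusps and elliptic points, then every automorphism, and every isomorphism between two such curves, is modular. We deduce that a Belyi map of degree at most $2g-2+g^{1/2-\eps}$ has the least possible degree, that almost every dessin d'enfant is determined by its curve up to permuting $0,1,\infty$, and that the number of curves of Belyi degree $d$ is asymptotic to $d!/6$.
\end{abstract}
\maketitle

\section*{Introduction}

For a subgroup $\Gamma<\PSL(\Z)$ of finite index, let $X_\Gamma$ be the compactification of $\Gamma\backslash\HH$. An isomorphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is \emph{modular} if it is induced by an element of $\PGL^+(\Q)$ conjugating $\Gamma_1$ to $\Gamma_2$. To ask whether all isomorphisms are modular is to ask whether the compact curve remembers its cusps and elliptic points.

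This question has been answered one family at a time. The curves $X_0(N)$ were treated in \cite{Ogg,KM,Elk,Har}, and the Cartan curves by Dose, Lido and Mercuri \cite{DLM}. The same authors recently handled all large prime levels, and conjectured that congruence curves of large genus have only modular automorphisms \cite{DLM2}. All these proofs use Hecke operators and reduction modulo primes. Almost all subgroups of $\PSL(\Z)$ are non-congruence, and for them these tools are missing. Nor can the answer always be positive: by Belyi's theorem \cite{Bel}, every curve over $\overline\Q$ is an $X_\Gamma$ in infinitely many unrelated ways.

We show that a numerical condition is enough.

\begin{namedtheorem}[Theorem \ref{thm:aut}]
For every $\eps>0$ there is $g_0$ with the following property. If $X_{\Gamma_1}$ and $X_{\Gamma_2}$ have genus $g\ge g_0$, and each has at most $g^{1/2-\eps}$ cusps and elliptic points in total, then every isomorphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is modular.
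\end{namedtheorem}

Nothing is assumed about the level, the reduction, the field of definition or the Laplace spectrum. The condition holds for almost all Belyi maps of large degree $d$, since they have about $3\log d$ cusps. This has consequences for the \emph{Belyi degree} of a curve, the least degree of a map to $\PP^1$ unramified outside $\{0,1,\infty\}$ (see \cite{Lit,JV}).

\begin{namedtheorem}[Corollary \ref{cor:belyi}]
Let $\beta$ be a Belyi map of degree $d\le 2g-2+g^{1/2-\eps}$ on a curve $X$ of genus $g\ge g_0$. Then $X$ has Belyi degree $d$. If the monodromy group of $\beta$ contains $A_d$, then $\beta$ is the only Belyi map of degree $d$ on $X$, up to permuting $0,1,\infty$.
\end{namedtheorem}

\begin{namedtheorem}[Corollary \ref{cor:count}]
The number of isomorphism classes of complex curves of Belyi degree $d$ is $(1+o(1))\,d!/6$.
\end{namedtheorem}

These results come from a statement about two arbitrary functions on a curve. In Section \ref{sec:defect} we define the \emph{defect} $c(f)$ of a function $f$, which measures how far $f$ is from an orbifold covering of the $j$-line without cusps.

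\begin{namedtheorem}[Theorem \ref{thm:main}]
Two non-constant functions $f_1,f_2$ of defect at most $g^{1/2-\eps}$ on a curve of genus $g\ge g_0$ satisfy a modular equation $\Phi_N(f_1,f_2)=0$.
\end{namedtheorem}

The closest results we know beyond the congruence case are the following two. Girondo and Gonz\'alez-Diez \cite{GG} proved that an extremal disc in a surface of genus at least $4$ is unique, which concerns torsion-free $\Gamma$ with a single cusp. Vasudevan \cite{Vas} counted equilateral triangulations in a Teichm\"uller ball, up to a factor exponential in the number of triangles.

Our theorem does not settle the conjecture of \cite{DLM2}, and it does not contain the results of \cite{DLM}. The Cartan curves of prime level have about $g^{1/2}$ cusps and lie just outside our range (see Remark \ref{rem:range}). We do not know whether the exponent $1/2$ is optimal.

The proof runs as follows. The hyperbolic metrics pulled back by $f_1$ and $f_2$ agree at most points up to a relative error of about $(c/g)^2$, where $c$ is the total defect. This is less than $1/g$. On the other hand, by the pigeonhole principle, the curve has many loops whose monodromy has trace only slightly larger than $g$. Traces are integers, so these loops have \emph{exactly} the same trace for $f_1$ and for $f_2$. This produces rational M\"obius transformations that approximately relate the two uniformizations on most of the curve. The logarithm of the error is strictly subharmonic, and this forces the error to vanish.

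The comparison of cusped and compact metrics goes back to Brooks \cite{Bro}. The use of integrality is in the spirit of closing lemmas such as that of \cite{EMV}, and we use Hopf's device of comparing past and future \cite{Hop}. Subharmonicity of the distance to a Hecke curve is also the basic tool of \cite{HT,BT}.

In Section \ref{sec:defect} we compare the metrics. In Section \ref{sec:words} we prove a combinatorial result that supplies enough loops. In Section \ref{sec:rational} we construct the rational transformations. In Section \ref{sec:equations} we prove Theorem \ref{thm:main}, and in Section \ref{sec:aut} we apply it to automorphisms and Belyi maps.

\section{The defect and hyperbolic metrics}\label{sec:defect}

Curves are smooth, projective and connected over $\C$. Hyperbolic metrics have curvature $-1$. We write $d(\cdot,\cdot)$ for the distance and $B(\tau,r)$ for discs in $\HH$.

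\begin{defi}
Let $f\colon X\to\PP^1$ be non-constant, with ramification index $e$ at a point $p$. We put $\omega_f(p)=0,\ e/3,\ e/2$ if $f(p)=\infty,\ 0,\ 1728$ respectively, and $\omega_f(p)=e$ otherwise. The \emph{defect} of $f$ is $c(f):=\sum_p|1-\omega_f(p)|$.
\end{defi}

The defect of $j\colon X_\Gamma\to\PP^1$ is at most the number of cusps and elliptic points. The Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
\tfrac16\deg f=2g-2+\sum_p(1-\omega_f(p)).
\end{equation}

Fix a curve $X$ of genus $g\ge2$ and non-constant functions $f_1,f_2$ on it. Put
\[
n:=\deg f_1,\qquad c:=c(f_1)+c(f_2).
\]
Let $\Sigma$ be the set where $\omega_{f_1}\ne1$ or $\omega_{f_2}\ne1$, so that $\#\Sigma\le3c$. Let $Z:=X\smallsetminus\Sigma$, with its complete hyperbolic metric $\rho$. Areas and the Laplacian $\Delta$ refer to $\rho$.

On the universal cover of $Z$ we can write $f_i=j\circ\tau_i$, where $\tau_i$ is a locally biholomorphic map to $\HH$, unique up to $\PSL(\Z)$. The metric of $\HH$ pulls back to a metric $\rho_i=e^{-u_i}\rho$ on $Z$, of area $\frac\pi3\deg f_i$. The Schwarz--Pick lemma, the curvature equation and (\ref{eq:RH}) give
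\begin{equation}\label{eq:u}
u_i\ge0,\qquad \Delta u_i=1-e^{-2u_i},\qquad \int_Z(1-e^{-2u_i})\le 8\pi c.
\end{equation}
Let $\Av$ be the operator that averages a function over unit discs of the universal cover. It preserves integrals over $Z$.

\begin{lem}\label{lem:small}
For $\frac12<s<1$ and $0<t\le1$ we have $\area\{u_i>t\}\ll_s c\,t^{-s}$.
\end{lem}
\begin{proof}
We claim that there are $\delta,\kappa\in(0,1)$, depending only on $s$, such that every solution $u\ge0$ of $\Delta u=1-e^{-2u}$ on $\HH$ with $u(z)\le\delta$ satisfies
\[
u\le1\text{ on }B(z,1),\qquad \Av(u^s)(z)\ge(1+\kappa)u(z)^s.
\]
Since $0\le\Delta u\le2u$, Harnack's inequality applies and gives the first assertion. Suppose that the second fails for a sequence of solutions with $\delta,\kappa\to0$. Then a subsequence of the functions $u/u(z)$ converges to a positive solution of $\Delta v=2v$ on $\HH$ with $\Av(v^s)(z)\le v(z)^s$. Such a function is the integral of the square of the Poisson kernel against a positive measure on $\partial\HH$ (see \cite[\S2]{Sul}), so $|\nabla v|\le2v$. Hence $\Delta(v^s)\ge2s(2s-1)v^s>0$, which contradicts the mean value inequality. This proves the claim.

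Put $\varphi=\min(u_i,1)^s$. The function $\Av\varphi-\varphi$ has integral zero. It is at least $\kappa\varphi$ on $\{u_i\le\delta\}$, and at least $-1$ on the complement, which has area $\ll_sc$ by (\ref{eq:u}). Thus $\int_Z\varphi\ll_sc$.
\end{proof}

\begin{lem}\label{lem:chart}
Let $r\ge1$ and $t>0$, and suppose that $\eta:=te^{2r}$ is smaller than a suitable absolute constant. Let $x\in Z$ satisfy $u_1(x),u_2(x)\le t$, and let $j(\tau_0)=f_1(x)$. There are holomorphic maps $z_x\colon B(\tau_0,r)\to Z$ and $F_x\colon B(\tau_0,r)\to\HH$, and a matrix $M_x\in\SL(\R)$, such that
\[
z_x(\tau_0)=x,\qquad f_1\circ z_x=j,\qquad f_2\circ z_x=j\circ F_x,\qquad d(F_x(\tau),M_x\tau)\ll\eta .
\]
Moreover $u_1\circ z_x\ll\eta$, and the lift of $z_x$ to the universal cover is within $O(\eta)$ of an isometry.
\end{lem}
\begin{proof}
Using isometries, view $\tau_i$ as a self-map of the unit disc with $\tau_i(0)=0$ and $\tau_i'(0)=e^{-u_i(x)}$, where $0$ lies over $x$. The function $1-\tau_i(\zeta)/\zeta$ has non-negative real part, and its value at $0$ lies in $[0,t]$. Its modulus is therefore at most $t(1+|\zeta|)/(1-|\zeta|)$. So $\tau_i$ is within hyperbolic distance $O(\eta)$ of an isometry on the disc of radius $r+3$. By Cauchy's estimates and Rouch\'e's theorem, $\tau_1$ has an inverse on $B(\tau_0,r)$ with derivative of norm $1+O(\eta)$. Let $z_x$ be its projection to $Z$, and let $F_x=\tau_2\circ\tau_1^{-1}$.
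\end{proof}

\section{Random words in $\SL(\Z)$}\label{sec:words}

This section does not involve the curve. Let $K$ be large and let $U_+,U_-$ be the elementary matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

\begin{defi}
An \emph{alphabet} is a set of $\asymp K^2$ matrices $\gamma\in\SL(\Z)$, called \emph{letters}, with entries in $[K,8K]$, such that the intervals $\gamma[0,\infty]$ are pairwise disjoint and the intervals $\gamma^T[0,\infty]$ are pairwise disjoint.
\end{defi}

These intervals have length $\asymp K^{-2}$ and lie in $[\frac18,8]$.

\begin{lem}\label{lem:alphabet}
There is an alphabet $\G$ such that $U_+\G$ and $U_-\G$ are also alphabets.
\end{lem}
\begin{proof}
Any two coprime integers in $[K,\frac65K]$ form the first column of a matrix in $\SL(\Z)$ with entries in $[K,4K]$. So there are $\asymp K^2$ matrices with entries in $[K,4K]$. Each is determined by its first column, or by its first row, up to $O(1)$ choices. Distinct fractions with denominators at most $4K$ differ by at least $(4K)^{-2}$. Hence each of these matrices violates one of the disjointness conditions with only $O(1)$ others, and a maximal subset $\G$ without violations is an alphabet. The same then holds for $U_\pm\G$, since $(U_\pm\gamma)^T[0,\infty]\subset\gamma^T[0,\infty]$.
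\end{proof}

Put $J=\operatorname{diag}(1,-1)$, and for a letter $\gamma$ put $\gamma^\flat=J\gamma^{-1}J$. This matrix has positive entries.

\begin{lem}\label{lem:escape}
Let $V\subsetneq M_2(\R)$ be a linear subspace, and let $\gamma,\delta$ be independent uniformly chosen letters from two alphabets. With probability $1-O(K^{-2})$, the subspace $V$ contains no matrix $J\gamma^\flat Q\,\delta^\flat J$ where $Q\ne0$ has non-negative entries.
\end{lem}
\begin{proof}
Let $\lambda\neq0$ be a linear form vanishing on $V$, and consider the bilinear form $(v,w)\mapsto\lambda(Jvw^TJ)$. If $V$ contains such a matrix, then by continuity this form vanishes for some non-zero $v$ in the cone spanned by the columns of $\gamma^\flat$ and some non-zero $w$ in the cone spanned by the rows of $\delta^\flat$. In terms of slopes, these cones are the intervals $\gamma^T[0,\infty]$ and $\delta[0,\infty]$, and the zero set of the form is a union of at most two monotone arcs. A monotone arc meets only $O(K^2)$ of the $\asymp K^4$ rectangles $\gamma^T[0,\infty]\times\delta[0,\infty]$.
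\end{proof}

Now fix an integer $m$; implied constants may depend on it. Let $\V$ be a set of $n$ \emph{vertices}, where
\begin{equation}\label{eq:K}
K^{2m}=nK^{29}.
\end{equation}
Suppose that all but $O(n/K)$ of the vertices are marked as \emph{good}. Let $(\G_k)_{k\in\Z}$ be alphabets, and let each letter $\gamma$ be given an arbitrary permutation $x\mapsto x\gamma$ of $\V$.

Choose $x_0\in\V$ and $\gamma_k\in\G_k$ uniformly and independently, and define $(x_k)_{k\in\Z}$ by $x_k=x_{k-1}\gamma_k$. Each $x_k$ is uniform and independent of the sequence of letters. For $I=[i,k]$, let $C(I)$ be the set of words $b\in\G_{i+1}\times\dots\times\G_k$ that lead from $x_i$ to $x_k$ and visit only good vertices, endpoints included. We write $[b]$ for the product of the letters of $b$, and $V(I)\subset M_2(\R)$ for the span of the $[b]$ with $b\in C(I)$. We say that $I$ is \emph{full} if $x_i,\dots,x_k$ are good and $V(I)=M_2(\R)$.

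\begin{prop}\label{prop:full}
A given interval $I_0$ of length $m$ is full with probability $1-O(1/K)$.
\end{prop}
\begin{proof}
We discard $O(1)$ events, each of probability $O(1/K)$. First, we may assume that all $x_k$ with $k\in I_0$ are good. Given the first of these vertices, fewer than $nK^{28}$ words with this property give $\#C(I_0)<K^{28}$. So by (\ref{eq:K}) we may assume $\#C(I_0)\ge K^{28}$.

Let $I'=[i,k]$ be a subinterval of $I_0$. The space $V(I')$ depends only on $x_i$ and $\gamma_{i+1},\dots,\gamma_k$, which are independent of $(\gamma_i,\gamma_{k+1})$. By Lemma \ref{lem:escape} we may assume, for all such $I'$, that
\begin{equation}\label{eq:escape}
V(I')=M_2(\R)\quad\text{or}\quad V(I')\text{ contains no matrix }J\gamma_i^\flat Q\,\gamma_{k+1}^\flat J\text{ as above}.
\end{equation}

Next fix $I\subset I_0$. We condition on the two end vertices of the walk on $I$, and on the event that it visits only good vertices. The word $a$ of the walk on $I$ is then uniform in $C=C(I)$. Suppose that $\#C\ge K^{10}$. Call a prefix or a suffix \emph{heavy} if at least half of the words of $C$ have it. There are $O(1)$ of these. Let $\alpha$ and $\beta$ be the lengths of the longest heavy prefix and suffix of $a$. Let $p$ be the prefix of $a$ of length $\alpha+2$, and $s$ the suffix of length $\beta+2$, taking the whole word if it is shorter. As $a$ varies in $C$, there are $O(K^8)$ possible pairs $(p,s)$. So we may assume that at least $K^{-9}\#C\ge K$ words of $C$ begin with $p$ and end with $s$. Then $p$ and $s$ do not cover $a$, and the interval $I'=[i,k]$ between them satisfies
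\[
\#C(I')\ge K^{-9}\#C(I).
\]

By the choice of $\alpha$ and $\beta$, some $b\in C$ differs from $a$ both among the first $\alpha+1$ letters and among the last $\beta+1$ letters. If $\gamma\ne\delta$ belong to the same alphabet, the disjointness conditions give $\gamma^{-1}\delta=\pm JQ_1$ and $\delta\gamma^{-1}=\pm Q_2J$, where $Q_1,Q_2$ have non-negative entries. We cancel the common initial and final letters of $a$ and $b$, apply this at the first and last differences, and write the remaining inverses as $\gamma^{-1}=J\gamma^\flat J$. This gives
\[
[p]^{-1}[b][s]^{-1}=\pm J\gamma_i^\flat Q\,\gamma_{k+1}^\flat J
\]
with $Q\ne0$ non-negative. Since $V(I)$ contains $[b]$ and $[p]V(I')[s]$, it follows from (\ref{eq:escape}) that
\[
\dim V(I)\ge\min(4,\dim V(I')+1).
\]
We may assume that this holds for every $I\subset I_0$ with $\#C(I)\ge K^{10}$. Starting from $I_0$, we can apply it three times, and the last set of words is non-empty. Hence $\dim V(I_0)=4$.
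\end{proof}

\section{Rational approximations}\label{sec:rational}

We return to the curve. Fix $0<\eps<\frac12$, assume $c(f_1),c(f_2)\le g^{1/2-\eps}$, and let $g$ be large. From now on implied constants may depend on $\eps$. By (\ref{eq:RH}) we have $n\asymp g$. Fix $m$ with $2m-29\ge160/\eps$, define $K$ by (\ref{eq:K}), and put
\[
t=n^{-1-\eps},\qquad r=3\log K,\qquad \eta=te^{2r}=tK^6 .
\]
Then $K^{40}\le n^{\eps/4}$, and consequently
\begin{equation}\label{eq:sizes}
n\le K^{2m}\le n^2,\qquad \eta\le1/n,\qquad \eta K^{2m+2}=o(1).
\end{equation}

Apply Lemma \ref{lem:small} with $(1+\eps)s=\frac12+\frac34\eps$. The set where $\max(u_1,u_2)>t$ has area $\ll n^{1-\eps/4}\le n/K$, and the same holds for its $\rho_1$-area. By averaging, we find $\tau_0\in B(2i,\frac1{10})$ such that the fibre $\V=f_1^{-1}(j(\tau_0))$ consists of $n$ points of $Z$, and all but $O(n/K)$ of them satisfy $u_1,u_2\le t$. These are our good vertices. For each of them we fix $z_x,F_x,M_x$ as in Lemma \ref{lem:chart}.

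Let $\gamma\in\SL(\Z)$ satisfy $d(\tau_0,\gamma\tau_0)\le r-2$, as all letters do. For good $x$ put $x\gamma:=z_x(\gamma\tau_0)\in\V$. Near $\tau_0$, the map $z_x\circ\gamma$ is the unique local lift of $j$ through $x\gamma$. Therefore $x\mapsto x\gamma$ is injective, and we extend it arbitrarily to a permutation of $\V$.

If $x$ and $y=x\gamma$ are both good, then $z_x\circ\gamma=z_y$ on $B(\tau_0,1)$. Hence $F_x\circ\gamma=\gamma'\circ F_y$ there, for some $\gamma'\in\SL(\Z)$ depending on $x$ and $\gamma$. The isometries $M_x\gamma$ and $\gamma'M_y$ are $O(\eta)$-close on this disc. So exactly one choice of the sign of $\gamma'$ gives
\[
M_x^{-1}\gamma'M_y=\gamma(1+O(\eta)).
\]
Let $b$ be a word of bounded length $l$ leading from $x$ to $y$ through good vertices, and let $[b]'$ be the product of the corresponding matrices $\gamma'$. Then
\begin{equation}\label{eq:transport}
M_x^{-1}[b]'M_y=[b]+O(\eta K^l).
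\end{equation}

The \emph{degree} of an element of $\PGL(\Q)$ is the absolute value of the determinant of a primitive integral representative. In estimates we use real representatives of determinant $\pm1$. Let $\mathcal A$ be the set of elements of $\PGL^+(\Q)$ of degree at most $n^9$.

\begin{prop}\label{prop:rational}
There is a set $\V_0$ of good vertices, with $\#(\V\smallsetminus\V_0)\ll n/K$, and there are elements $A_x\in\mathcal A$ for $x\in\V_0$, such that:
\begin{enumerate}
\item $M_x^{-1}A_x=\pm1+O(1/n)$;
\item if $U\in\{U_+,U_-\}$ and $x,xU\in\V_0$, then $A_xU=U'A_{xU}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\G$ be as in Lemma \ref{lem:alphabet}. For each $U\in\{1,U_+,U_-\}$ we run the walk of Section \ref{sec:words} with $\G_1=U\G$ and $\G_k=\G$ for $k\neq1$. By Proposition \ref{prop:full}, with probability $1-O(1/K)$ all subintervals of $[-m,6m]$ of length $m$ are full, and then so are those of length $m+1$. We assume this in the first three steps.

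\emph{Step 1: a full interval gives a rational transformation.}
Let $I=[i,k]$ be full, of length at most $m+1$, and let $a$ be the word of the walk on $I$. The pairing $\langle P,Q\rangle=\operatorname{tr}(P\operatorname{adj}Q)$ on $M_2$ is non-degenerate and invariant under left and right multiplication by $\SL$. For $b_1,b_2\in C(I)$, (\ref{eq:transport}) and (\ref{eq:sizes}) give
\[
\langle[b_1]',[b_2]'\rangle-\langle[b_1],[b_2]\rangle\ll\eta K^{2m+2}=o(1).
\]
The left side is an integer, so it is zero. Since $I$ is full, the assignment
\[
[b][a]^{-1}\longmapsto[b]'([a]')^{-1},\qquad b\in C(I),
\]
extends to a unique linear isometry $R_I$ of $M_2(\Q)$. It fixes $1$, so it preserves the space of traceless matrices. The special orthogonal group of that space is $\PGL$. Hence $R_I$ acts on it as $\pm\operatorname{Ad}A(I)$, for a unique $A(I)\in\PGL(\Q)$.

Suppose that $I$ has length $m$. Choose a basis of $M_2(\Q)$ among the integral matrices $[b][a]^{-1}$, which have norm $\ll K^{2m}$. Its determinant is a non-zero integer $D\ll K^{8m}$, and $DR_I$ preserves $M_2(\Z)$. By the Smith normal form, the degree of $A(I)$ divides $D$, so it is at most $n^9$. By (\ref{eq:transport}) and Cramer's rule, $\operatorname{Ad}(M_{x_i}^{-1})\circ R_I$ has norm $\ll K^{8m}$. Thus
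\begin{equation}\label{eq:crude}
\|M_{x_i}^{-1}A(I)\|\ll K^{4m}.
\end{equation}

\emph{Step 2: the transformation does not depend on the interval.}
Define $G_k$ and $G_k'$, for $-m\le k\le 6m$, by $G_0=G_0'=1$, $G_k=G_{k-1}\gamma_k$ and $G'_k=G'_{k-1}\gamma_k'$. For $I=[i,k]$ put $\hat A(I)=G_i'A(I)G_i^{-1}$.

Let $I\subset I^+$ be full intervals of lengths $m$ and $m+1$, with words $a$ and $pas$. For $b\in C(I)$ we have $pbs\in C(I^+)$. Hence $R_{I^+}\circ\operatorname{Ad}[p]=\operatorname{Ad}[p]'\circ R_I$, which means that $\hat A(I^+)=\hat A(I)$. Sliding the interval, we see that $\hat A(I)$ has the same value $A$ for all $I\subset[-m,6m]$ of length $m$.

\emph{Step 3: $M_{x_0}^{-1}A$ almost fixes a direction.}
Let $k=5m$, and put
\[
E=M_{x_0}^{-1}A,\qquad E_k=M_{x_k}^{-1}A([k,k+m]),\qquad H=M_{x_0}^{-1}G_k'M_{x_k}.
\]
Then $EG_k=\pm HE_k$ by Step 2, and $H=G_k+O(\eta K^k)$. Let $e_1$ be the first basis vector. We have $|He_1|\asymp|G_ke_1|\asymp K^k$, and (\ref{eq:crude}) gives
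\[
|EG_ke_1|\gg K^{k-4m},\qquad |\det(EG_ke_1,He_1)|=|\det(E_ke_1,e_1)|\ll K^{4m}.
\]
So the lines through $EG_ke_1$ and $He_1$ make an angle $\ll K^{-2m}$. The lines through $He_1$ and $G_ke_1$ make an angle $\ll\eta$. Therefore $E$ moves the point $G_k\infty\in\gamma_1[0,\infty]$ by $O(1/n)$.

\emph{Step 4: past and future.}
Let $\V_0$ be the set of good $x$ such that, for each of the three choices of $U$, the event assumed above has probability at least $0.9$ given $x_0=x$. Its complement has $O(n/K)$ elements.

Fix $x_0=x\in\V_0$. Where defined, $\hat A([-m,0])$ depends only on the letters $\gamma_k$ with $k\le0$, and its law does not depend on $U$. On the other hand, $A([0,m])$ depends only on the letters with $k>0$. These two independent variables agree with probability at least $0.9$. So the first takes some value $A_x$ with probability at least $0.9$, and for each $U$ we have $A=A([0,m])=A_x$ with probability at least $0.8$.

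Take $U=1$. By Step 3, for more than half of the $\gamma\in\G$, the map $M_x^{-1}A_x$ moves some point of $\gamma[0,\infty]$ by $O(1/n)$. These intervals are short and disjoint, and their total length is $\gg1$. So three of these points are at mutual distances $\gg1$. This proves (1), and in particular $A_x\in\mathcal A$.

Finally, let $U=U_\pm$ and $xU\in\V_0$. A walk from $x$ with first letter $U\gamma$ is the same as a walk from $xU$ with first letter $\gamma$, and $(U\gamma)'=U'\gamma'$. So the value of $A([0,m])$ for the first walk is obtained from its value for the second by $A\mapsto U'AU^{-1}$. Comparing the most probable values gives (2).
\end{proof}

\section{Modular equations}\label{sec:equations}

\begin{thm}\label{thm:main}
For every $\eps>0$ there is $g_0$ with the following property. Let $f_1,f_2$ be non-constant functions of defect at most $g^{1/2-\eps}$ on a curve $X$ of genus $g\ge g_0$. Then there are $A\in\PGL^+(\Q)$ and a holomorphic map $z$ from a disc in $\HH$ to $X$ such that $f_1\circ z=j$ and $f_2\circ z=j\circ A$. In particular $\Phi_N(f_1,f_2)=0$, where $N$ is the degree of $A$.
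\end{thm}

We keep the notation of Section \ref{sec:rational} and suppose that the conclusion fails. For $x\in\V_0$ put $E_x=A_x^{-1}\circ F_x$. This map is not the identity, but it moves every point of $B(\tau_0,r)$ by $o(1)$. We first show that it is usually much closer to the identity than this. Put $\ell=(\log n)^2$ and $L=(\log n)^{3/2}$. Let $\mathcal F$ be the part of the open standard fundamental domain where $\im\tau<\ell$.

\begin{lem}\label{lem:tiny}
There is a set $Z_1\subset Z$, with $\area(Z\smallsetminus Z_1)=o(n)$, each point of which has the form $z_x(\tau)$ with $x\in\V_0$, $\tau\in\mathcal F$ and
\[
d(E_x(\zeta),\zeta)\le e^{-\kappa L}\qquad\text{for all }\zeta\in B(\tau,4).
\]
Here $\kappa>0$ is an absolute constant.
\end{lem}
\begin{proof}
Call $x\in\V_0$ \emph{deep} if $x\gamma\in\V_0$ for all $\gamma\in\SL(\Z)$ with $\|\gamma\|\le\ell^2$. All but $O(\ell^8n/K)$ vertices are deep. By Euclid's algorithm, every $\gamma$ is a word in $U_\pm^{\pm1}$ whose initial products have norm $\ll\|\gamma\|$. So Proposition \ref{prop:rational}(2) gives $E_x\circ\gamma=\gamma\circ E_{x\gamma}$ whenever $x$ is deep and $\|\gamma\|\ll\ell$.

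Let $\mathcal F^+$ be the $20$-neighbourhood of $\mathcal F$. If $z_x(\tau)=z_y(\tilde\tau)$ with $x,y$ deep and $\tau,\tilde\tau\in\mathcal F^+$, then $z_y=z_x\circ\gamma$ for some $\gamma$ with $\gamma\tilde\tau=\tau$. In that case $\|\gamma\|\ll\ell$ and $y=x\gamma$. Hence the formula
\[
\psi(z_x(\tau))=\log\sinh^2\frac{d(E_x(\tau),\tau)}2=\log\frac{|E_x(\tau)-\tau|^2}{4\im E_x(\tau)\,\im\tau}
\]
defines a function $\psi\le0$ on the union of the sets $z_x(\mathcal F^+)$ with $x$ deep. The term $-\log\im\tau$ has Laplacian $1$ for $\rho_1$, and the other terms are subharmonic. As $u_1$ is small on this set, $\Delta\psi\ge\frac12$.

Let $Z_0$ be the union of the disjoint sets $z_x(\mathcal F)$ with $x$ deep. Each has $\rho_1$-area $\frac\pi3-\frac1\ell$, while $\area(Z)=\frac\pi3n+O(c)$. So $\area(Z\smallsetminus Z_0)\ll n/\ell$. In the universal cover, $\psi$ is defined on the disc of radius $12$ about every point over $Z_0$.

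Define $\varphi=\max(\Av\psi,-L)$ within distance $1$ of $Z_0$, and $\varphi=0$ elsewhere. On $Z_0$ we have $\Av\Av\psi\ge\Av\psi+\kappa_1$, with $\kappa_1>0$ absolute. So $\Av\varphi-\varphi$ is non-negative on $Z_0$, and at least $\kappa_1$ at the points of $Z_0$ where $\Av\psi>-L$. Outside $Z_0$ it is at least $-L$. Its integral is zero, so the complement of $Z_1:=Z_0\cap\{\Av\psi\le-L\}$ has area $\ll Ln/\ell=o(n)$.

If $z'$ is within distance $5$ of $z\in Z_1$, the disc of radius $6$ about $z'$ contains the unit disc about $z$. Since $\psi$ is subharmonic and non-positive, we get $-\psi(z')\gg L$.
\end{proof}

To finish, we build a function on all of $Z$ whose Laplacian has too much mass. We use the following standard consequence of \cite[Theorem 4.4.5]{Hor}: there is an absolute constant $C_0$ such that, if $\psi\le0$ is subharmonic on $B(\tau,3)$ and $\sup_{B(\tau,2)}\psi\ge-h$ with $h>0$, then for all $k>0$
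\begin{equation}\label{eq:cartan}
\area\{\zeta\in B(\tau,1):\psi(\zeta)\le-kh\}\le C_0e^{-k/C_0}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In this proof gradients, the Laplacian $\Delta_1$ and the area element $dA_1$ refer to $\rho_1$. Inequalities for Laplacians are meant in the sense of distributions, and $C$ denotes absolute constants.

\emph{Step 1: local invariants.}
Near a point of $Z$ use the coordinate $\tau=\tau_1$, and write $\tau_2=F(\tau)$. Let $O_F(\tau)\in\PSL(\C)$ be the M\"obius transformation that agrees with $F$ to second order at $\tau$. It is holomorphic in $\tau$, and if $S$ is the Schwarzian derivative of $F$, then
\begin{equation}\label{eq:osc}
O_F^{-1}\,\frac{dO_F}{d\tau}=-\frac{S(\tau)}2\begin{pmatrix}\tau&-\tau^2\\1&-\tau\end{pmatrix}.
\end{equation}
Let $\|\cdot\|_\tau$ be the Hilbert--Schmidt norm after conjugating by an element of $\SL(\R)$ that takes $\tau$ to $i$. For $A\in\mathcal A$, let $\Xi_A$ be the traceless part of $A^{-1}O_F$, which is defined up to sign. Put
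\[
\sigma_A=\|\Xi_A\|_\tau,\qquad v_A=\frac{|(1,-\tau)\,\Xi_A\,(\tau,1)^T|}{\im\tau},\qquad q=|S|\,(\im\tau)^2 .
\]
A change of the branches $\tau_1,\tau_2$ fixes $q$ and permutes the pairs $(\sigma_A,v_A)$. When $\sigma_A$ is small, $A^{-1}O_F=\pm1+O(\sigma_A)$ in the norm $\|\cdot\|_\tau$, and
\[
d(A^{-1}F(\tau),\tau)\asymp v_A\ll\sigma_A .
\]
By our assumption $v_A$ does not vanish identically. Since $\Xi_A$ and $S$ are holomorphic and the norms have bounded curvature,
\begin{equation}\label{eq:lap}
\Delta_1\log v_A\ge1,\qquad\Delta_1\log\sigma_A\ge-C,\qquad\Delta_1\log q\ge-2.
\end{equation}
If $q$ vanishes identically, the terms involving it below are omitted.

Fix a smooth $\PSL(\Z)$-invariant function $y\ge1$ on $\HH$ that equals $\im\tau$ for $\im\tau\ge2$. Put $\theta=n^{-20}/y(\tau)$. This is a function on $Z$, and $\log\theta$ has bounded gradient and Laplacian.

At each point, at most one $A\in\mathcal A$ satisfies $\sigma_A<\theta$. Indeed, suppose that $A_1$ and $A_2$ do, and take $\tau$ in the standard fundamental domain. Then $A_1^{-1}A_2=\pm1+O(n^{-20})$. Multiplying by a scalar between $1$ and $n^9$ makes this matrix integral, so it is scalar. Let $W\subset Z$ be the open set where such an $A$ exists. On $W$ this $A$ is locally constant, and we write $\sigma,v$ for $\sigma_A,v_A$.

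\emph{Step 2: a global function.}
Let $k\ge1$ be a constant, to be chosen in Step 3. Let $\chi$ be a smooth non-decreasing function with $\chi(s)=s$ for $s\le-3k$ and $\chi(s)=-2k$ for $s\ge-k$. Define
\[
\mu=\max\Big(\log\frac v\theta,\ k\log\frac\sigma\theta\Big)\ \text{ on }W,\qquad
\Phi=\begin{cases}\chi(\mu)&\text{on }W,\\-2k&\text{on }Z\smallsetminus W,\end{cases}
\]
and
\[
\Psi=\log\theta+\max\Big(\Phi,\ k\log\frac q\theta\Big).
\]
Near a point of $Z\smallsetminus W$ we have $\sigma_A\ge\theta/2$ for all $A$, so $\Phi$ is constant there. We claim that, for a constant $C_k$ depending only on $k$,
\begin{equation}\label{eq:everywhere}
\Delta_1\Psi\ge-C_k\quad\text{on }Z.
\end{equation}
Where $q>\theta/2$, the term involving $q$ is the larger one, and we use (\ref{eq:lap}). On $W\cap\{q<\theta\}$ we have $\Delta_1\mu\ge-Ck$, and (\ref{eq:osc}) shows that $|\nabla v|$ and $|\nabla\sigma|$ are $O(\theta)$. Hence $|\nabla\mu|\ll_k1$ wherever $\mu>-3k-1$, a region that contains the points where $\chi''(\mu)\ne0$. The chain rule then gives $\Delta_1\Phi\ge-C_k$ on $\{q<\theta\}$. Lower bounds for the Laplacian are preserved by maxima, so (\ref{eq:everywhere}) follows.

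\emph{Step 3: the mass of $\Delta_1\Psi$ is large.}
Let $T$ be the union of the sets $z_x(B(\tau,1))$, for $z_x(\tau)\in Z_1$ as in Lemma \ref{lem:tiny}. For one of them, let $e^{-h}$ be the supremum of $d(E_x(\zeta),\zeta)$ on $B(\tau,2)$. Then $\kappa L\le h<\infty$. By Cauchy's estimates, $\sigma_{A_x}$ and $q$ are $O(e^{-h})$ on $B(\tau,1)$, while $\theta\ge n^{-21}$ there. So this disc lies in $W$, and both $\log(\sigma/\theta)$ and $\log(q/\theta)$ are at most $-h/2$ on it. In particular $\Phi=\mu$ on this disc, and so
\[
\Delta_1\Psi\ge-Ck\quad\text{on }T.
\]
Let $T^+\subset T$ be the open set where $\log(v/\theta)$ exceeds both $k\log(\sigma/\theta)$ and $k\log(q/\theta)$. On $T^+$ we have $\Psi=\log v$, so $\Delta_1\Psi\ge1$.

A point of our disc outside $T^+$ satisfies $\log v\le-kh/2$. The function $\log v_{A_x}$ is subharmonic and negative on $B(\tau,3)$, with supremum at least $-2h$ on $B(\tau,2)$. By (\ref{eq:cartan}), the average under $\Av$ of the indicator function of $T\smallsetminus T^+$ is at most $Ce^{-k/C}$ on $Z_1$. Integrating over $Z$ gives $\area(T\smallsetminus T^+)\le Ce^{-k/C}n+o(n)$. Together with (\ref{eq:everywhere}) and $\area(Z\smallsetminus T)=o(n)$, this yields
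\[
\int_Z\Delta_1\Psi\,dA_1\ge\Big(\frac\pi3-Cke^{-k/C}-o_k(1)\Big)n .
\]
We fix $k$ so large that the right side is at least $n/2$ for large $n$.

\emph{Step 4: the mass of $\Delta_1\Psi$ is small.}
Let $p\in\Sigma$, let $w$ be a local coordinate centred at $p$, and put $\omega=\omega_{f_1}(p)$. Near $p$ we have $\rho_1=e^{\lambda}|w|^{\omega-1}|dw|$, where $\Delta_1\lambda=1$, and both $\lambda$ and $\log\theta$ are $o(\log\frac1{|w|})$ as $w\to0$. The quadratic differential $S\,d\tau^2$ is the difference of the Schwarzians of $\tau_2$ and $\tau_1$ with respect to $w$, so it has at most a double pole at $p$. Hence
\[
\Psi\le(2k\omega+o(1))\log\tfrac1{|w|}.
\]
The function $\Psi+C_k\lambda+(2k\omega+1)\log|w|$ is subharmonic for $w\neq0$ and bounded above, so it is subharmonic across $p$. The Laplacian of $\lambda$ has no atom at $p$. Therefore the Laplacian of $\Psi$ extends to a finite signed measure on $X$, with mass at least $-2\pi(2k\omega+1)$ at $p$. Its total mass is zero because $X$ is compact. So
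\[
\int_Z\Delta_1\Psi\,dA_1\le2\pi\sum_{p\in\Sigma}(2k\,\omega_{f_1}(p)+1)\ll kc=o(n).
\]
This contradicts Step 3.
\end{proof}

\section{Automorphisms}\label{sec:aut}

Fix $\eps>0$, and let $g_0\ge3$ be as in Theorem \ref{thm:main}.

\begin{thm}\label{thm:aut}
Let $\Gamma_1,\Gamma_2<\PSL(\Z)$ have finite index. Suppose that $X_{\Gamma_1}$ and $X_{\Gamma_2}$ have genus $g\ge g_0$, and that each has at most $g^{1/2-\eps}$ cusps and elliptic points in total. Then every isomorphism $u\colon X_{\Gamma_1}\to X_{\Gamma_2}$ is modular. In particular $\operatorname{Aut}(X_{\Gamma_1})\cong\mathcal N/\Gamma_1$, where $\mathcal N$ is the normalizer of $\Gamma_1$ in $\PGL^+(\Q)$.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:main} to $f_1=j$ and $f_2=j\circ u$. Let $\pi_i\colon\HH\to X_{\Gamma_i}$ be the projections. On a small disc we have $z=\pi_1\circ\gamma_1$ and $u\circ z=\pi_2\circ\gamma_2A$, for some $\gamma_1,\gamma_2\in\PSL(\Z)$. Put $B=\gamma_2A\gamma_1^{-1}$. By analytic continuation, $u\circ\pi_1=\pi_2\circ B$ on $\HH$. Since $u$ is bijective, $B\Gamma_1B^{-1}=\Gamma_2$.
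\end{proof}

\begin{rem}\label{rem:range}
Some bound on the number of cusps and elliptic points is necessary. The hyperelliptic involution of $X_0(37)$ sends cusps to non-cusps, and it lifts to the \'etale covers defined by $H_1(X_0(37),\Z/N\Z)$. These covers are curves $X_\Gamma$ of unbounded genus $g$ with $6(g-1)$ cusps and elliptic points. The exponent $1/2$ is needed for the last estimate in (\ref{eq:sizes}). A Cartan curve of prime level $p$ has genus $\asymp p^2$ and $\asymp p$ cusps, so it just fails our hypothesis.
\end{rem}

Belyi maps $\beta\colon X\to\PP^1$ of degree $d$ correspond to conjugacy classes of subgroups $\Gamma$ of index $d$ in the free group $\Gamma(2)<\PSL(\Z)$. The curve $X=X_\Gamma$ then has $d-2g+2$ cusps and no elliptic points. The group $S_3=\PSL(\Z)/\Gamma(2)$ acts on Belyi maps by permuting $0,1,\infty$.

\begin{cor}\label{cor:belyi}
Let $\beta$ be a Belyi map of degree $d\le2g-2+g^{1/2-\eps}$ on a curve $X$ of genus $g\ge g_0$. Then $X$ has Belyi degree $d$. If the monodromy group of $\beta$ contains $A_d$, then the Belyi maps of degree $d$ on $X$ are exactly the maps $s\circ\beta$ with $s\in S_3$.
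\end{cor}
\begin{proof}
Let $\beta'$ be a Belyi map on $X$ of degree at most $d$, and let $\Gamma,\Gamma'$ correspond to $\beta,\beta'$. By Theorem \ref{thm:aut}, the identity of $X$ is induced by some $B\in\PGL^+(\Q)$ with $B\Gamma B^{-1}=\Gamma'$. Comparing covolumes gives $\deg\beta'=d$.

Now suppose that the monodromy group contains $A_d$, and note that $d\ge 2g+1\ge7$. Then $\Gamma$ is maximal in $\Gamma(2)$. It is not a congruence subgroup, since the non-abelian composition factors of the groups $\Gamma(2)/\Gamma(2N)$ have the form $\PSL(\mathbb F_p)$. So the congruence subgroup $\Gamma(2)\cap B^{-1}\Gamma(2)B$, which contains $\Gamma$, equals $\Gamma(2)$. Comparing covolumes again, $B$ normalizes $\Gamma(2)$. It therefore induces an automorphism $s$ of $\PP^1\smallsetminus\{0,1,\infty\}$ with $\beta'=s\circ\beta$.
\end{proof}

\begin{cor}\label{cor:count}
The number of isomorphism classes of complex curves of Belyi degree $d$ is $(1+o(1))\,d!/6$.
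\end{cor}
\begin{proof}
Isomorphism classes of Belyi maps of degree $d$ are conjugacy classes of transitive pairs $(\sigma_0,\sigma_1)\in S_d^2$. By Burnside's lemma, the number of classes of all pairs is the sum of the orders of the centralizers, taken over the cycle types. There are at most $2^k$ types that move exactly $k$ points, and each has a centralizer of order at most $(d-k)!\,k^{k/2}$. So there are at most $(1+o(1))\,d!$ classes. Here the terms with $k\le d/100$ are bounded using $d!/(d-k)!\ge(d/2)^k$, and the others using $d!/(d-k)!\ge k!$.

By Dixon's theorem \cite{Dix}, almost all pairs generate $A_d$ or $S_d$, and such pairs have trivial centralizer. A uniform permutation has at most $1+\log d$ cycles on average. So for almost all pairs, $\sigma_0$, $\sigma_1$ and $\sigma_0\sigma_1$ have at most $(\log d)^2$ cycles in total. Thus there are $(1+o(1))\,d!$ classes of Belyi maps of degree $d$, and all but $o(d!)$ of them satisfy both hypotheses of Corollary \ref{cor:belyi} with $\eps=\frac14$.

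Suppose that a class is fixed by an element of $S_3$ of order $l\in\{2,3\}$, and that the Belyi map has no non-trivial deck transformations. Then this element lifts to an automorphism of order $l$ of the curve. So the map is pulled back from a cover of degree $d$ of the quotient orbifold, whose fundamental group is $\Z*\Z/l\Z$. The number of such covers is at most
\[
\frac{\#\operatorname{Hom}(\Z*\Z/l\Z,S_d)}{(d-1)!}=d\cdot\#\{\sigma\in S_d:\sigma^l=1\}=o(d!).
\]
Hence the classes form $(1+o(1))\,d!/6$ orbits under $S_3$. Every curve of Belyi degree $d$ comes from one of these orbits. By Corollary \ref{cor:belyi}, all but $o(d!)$ of the orbits give pairwise non-isomorphic curves of Belyi degree $d$.
\end{proof}

\end{document}
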